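\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Tr{{\rm Tr}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{{\rm E}}
\def\P{{\rm P}}
\def\rr{{\rm r}}
\def\bb{{\rm b}}
\def\lr{\leftrightarrow}
\def\pf{\noindent{\sl Proof: }}
\def\qed{\hfill$\Box$\medskip}
\begin{document}

\title{Bose--Einstein Condensation of the Hard-Core\\
Lattice Gas away from Half Filling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The gas of hard-core bosons on $\Z^d$ is shown to have condensed equilibrium states
at every density in an interval around $1/2$, at low temperature for $d\ge3$ and at
zero temperature for $d\ge2$. These states break the gauge symmetry and have
off-diagonal long-range order, and their position point fields are mixing.
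Equivalently, the spontaneous magnetization of the spin-$1/2$ XY model survives a
weak uniform transverse field. Reflection positivity gives condensation only at
density exactly $1/2$. We leave that density by means of an exact Markov chain
description of the curves on which two independent copies of the gas disagree.
This description is also given in an abstract form.
\end{abstract}

\section{Introduction}

Tamura and Ito \cite{TI} derived the position point field of the condensed ideal Bose
gas, and found the condensate in it as a separate component. Their analysis rests on
exact formulas which are lost once the particles interact. Our purpose is to construct
condensed states, for a whole interval of densities, in a gas which is neither dilute
nor weakly coupled.

We consider bosons hopping on $\Z^d$ with at most one particle per site, the model of
liquid helium of \cite{MM}. Condensation was proved by Dyson, Lieb and Simon
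\cite{DLS} at low temperature for $d\ge3$, and by Kennedy, Lieb and Shastry \cite{KLS}
in the ground state for $d\ge2$. A staggered potential was added in \cite{ALSSY}.
These proofs use reflection positivity, which relies on particle--hole symmetry and
so forces the density to be $1/2$. To remove this restriction is a long-standing
problem. The recent preprints \cite{O1,O2} establish condensation for hard spheres in
the dilute regime, and \cite{O3} establishes spontaneous magnetization for the
isotropic Heisenberg ferromagnet. These results do not cover the present gas near half
filling, and we know of no earlier one which does.

In this paper we show that the order parameter at small chemical potential is almost
as large as at half filling. This holds at every temperature at which the half-filled
gas is condensed, uniformly down to zero temperature, and it gives condensed states at
all densities near $1/2$ (Theorem \ref{main}). Condensation is meant in Bogoliubov's
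sense: a symmetry breaking field is removed after the thermodynamic limit. We do not
reach all densities, and we do not estimate the zero mode in a finite box without
the field.

The proof is a bootstrap. Two independent copies of the gas disagree on a family of
space-time curves, and the condensate is carried by the open ones. A weak decay
assumption on the truncated correlation implies, through the Lee--Yang property, that
the open curves leave only small holes. After a suitable conditioning, the endpoint of
an open curve is distributed exactly as that of a Markov chain. Potential theory then
returns a better decay than was assumed. It also shows that local observables hardly
change while the field is removed.

Several ingredients are borrowed. Exchanging two copies along curves is familiar from
the double dimer model (see \cite{CSW}) and from the classical XY model \cite{EL}. The
Lee--Yang property goes back to \cite{A,SF}, and its use for moment bounds to
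\cite{N}. The averaging of determinants over random transpositions is related to
\cite{MSS} and to the BEST theorem on Euler tours. Our estimate of the holes follows
the tree embedding argument of \cite{R}.

The Markov chain description is given in \S2, in a purely combinatorial setting. In \S3 we
state and prove the result on the thermodynamic limit. The appendix contains the form
of the Lee--Yang theorem which we need.

\section{Abstract formulation of random wirings}

Consider a finite set of {\sl wires} and a finite set of {\sl cells}. Each cell $c$ has
a set $I_c$ of incoming wires and a set $O_c$ of outgoing wires, with $|I_c|=|O_c|$.
The $I_c$ are pairwise disjoint, and so are the $O_c$. A wire which is in no $I_c$ is a
{\sl sink}. A {\sl wiring} is a family of bijections $\pi_c:I_c\to O_c$, regarded as one
injective map $\pi$ defined off the sinks. If $\pi$ has no cycle, its iteration leads
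from each wire $e$ to a sink ${\rm end}(e)$.

Let $w_c$ be a probability law for $\pi_c$. We give $\pi$ the law $\prod_cw_c$
conditioned on having no cycle, an event which we assume to have positive probability.
Some of the cells are designated as {\sl mixing}.

\medskip
\noindent{\bf Condition M.} {\sl There is $\epsilon_*>0$ such that
$w_c(\pi_c)\ge\epsilon_*$ for every mixing cell $c$ and every bijection $\pi_c$.}
\medskip

Define a graph $\Gamma$ on the wires. A mixing cell contributes an edge between any two
wires of $I_c\cup O_c$. Any other cell contributes the edges $\{e,\pi_c(e)\}$.

\begin{thm}\label{wiring}
Assume Condition M, and let $f$ be a real function on the sinks. On an extension of the
probability space there is a $\sigma$-field $\cal G$ such that
$u(e)=\E[f({\rm end}(e))\,|\,{\cal G}]$ has the following properties almost surely.

{\rm (i)} There are numbers ${\cal E}_c\ge0$ with $\sum_c{\cal E}_c\le\sum f^2$ such
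that
\[
 |u(e)-u(e')|^2\le C|{\cal B}|\sum_{c\in\cal B}{\cal E}_c
\]
whenever $e$ and $e'$ are joined in $\Gamma$ by edges of cells in the set $\cal B$. Here
$C$ depends only on $\epsilon_*$.

{\rm (ii)} Every wire $e$ is joined to a sink by a path of $\Gamma$ on which
$u\ge u(e)$.
\end{thm}

Note that Condition M bounds the number of wires of a mixing cell. For such a cell, list
all transpositions of $O_c$, keep each independently with probability $\epsilon$, and
let $\theta_c$ be the product of those kept.

\begin{lem}\label{factor}
For some $\epsilon\in(0,1/2)$ depending only on $\epsilon_*$, $w_c$ is the law of
$\theta_c\circ\pi'_c$, where $\pi'_c$ is a random bijection independent of $\theta_c$.
\end{lem}
\pf In the group algebra, $(1-\epsilon)+\epsilon t$ has the inverse
$((1-\epsilon)-\epsilon t)/(1-2\epsilon)$ for each transposition $t$. So the law $\nu$
of $\theta_c$ has an inverse, which tends to the identity as $\epsilon\to0$. For small
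$\epsilon$, $\nu^{-1}*w_c$ is therefore non-negative, and it has mass one.\qed

\noindent({\sl Proof of Theorem \ref{wiring}})

\noindent Put $\pi'_c=\pi_c$ for the non-mixing cells, and let $\cal G$ be generated by
all the $\pi_c'$. Given $\cal G$, the indicators $s_i$ of the kept transpositions are
independent coins conditioned on the absence of cycles.

Let $(Tv)(e)=v(\pi(e))$, with $Tv=0$ on the sinks. Then $T=T(s)$ is a fixed matrix times
a product of matrices $1-s_ib_ib_i^{\rm t}$, where $b_i=\delta_e-\delta_{e'}$ for the
transposition of $e$ and $e'$. This formula defines $T(s)$ for real $s$, and changing one
$s_i$ is a perturbation of rank at most one. Hence every minor of $1-T(s)$ is affine in
each $s_i$. Its mean over the {\sl unconditioned} coins is thus the same minor of
$1-\bar T$, where $\bar T=T(\epsilon,\dots,\epsilon)$.

For $0<\lambda<1$ we have $\det(1-\lambda T)=\prod_{\rm cycles}(1-\lambda^{\rm length})$.
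For a sink $y$, the entry $(1-\lambda T)^{-1}(e,y)$ is $\lambda^k$ if $\pi^k(e)=y$, and
is zero if there is no such $k$. Letting $\lambda\to1$, we get
\[
 \det(1-T)=1_{\{\text{no cycle}\}},\qquad
 {\rm adj}(1-T)(e,y)=1_{\{\text{no cycle},\ {\rm end}(e)=y\}} .
\]
Taking means and dividing gives
\begin{equation}\label{markov}
 u=(1-\bar T)^{-1}f ,
\end{equation}
where $f$ is extended by zero. Now $\bar T$ is the transition matrix of a Markov chain
which moves along edges of $\Gamma$ and is stopped at the sinks. It reaches a sink almost
surely, since $1-\bar T$ is invertible. By (\ref{markov}), $u$ is harmonic for this chain
and equals $f$ on the sinks. If the component of $e$ in $\{u\ge u(e)\}$ contained no
sink, stopping the chain at its exit from that component would give $u(e)<u(e)$. This
proves (ii).

Put ${\cal E}_c=\sum_{O_c}u^2-\sum_{I_c}u^2$. Then $\sum_c{\cal E}_c\le\sum f^2$. In a
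non-mixing cell, $u(e)=u(\pi_c(e))$ and ${\cal E}_c=0$. In a mixing cell, $u|_{I_c}$ is,
up to relabelling, the image of $u|_{O_c}$ under the product of the contractions
$(1-\epsilon)+\epsilon t$. This product preserves the norm of a vector only if every $t$
fixes it, that is, only if it is constant. Since finitely many such products occur, the
oscillation of $u$ on $I_c\cup O_c$ is at most $C{\cal E}_c^{1/2}$. A shortest path uses
each mixing cell at most once, so (i) follows from the Schwarz inequality.\qed

\section{The Thermodynamic Limit}

Let $\Lambda=(\Z/L\Z)^d$, where $L$ is a power of $2$. On $\bigotimes_{x\in\Lambda}\C^2$
let $a_x$ be the operator $|0\rangle\langle1|$ at $x$, and put
\[
 n_x=a_x^*a_x,\qquad X_x=a_x^*+a_x,\qquad Y_x=i(a_x^*-a_x).
\]
The Hamiltonian is
\[
 H=-\sum_{\{x,y\}}(a_x^*a_y+a_y^*a_x)-\mu\sum_x(n_x-\tfrac12)-h\sum_xX_x ,
\]
where the first sum runs over nearest neighbour bonds. We write $\langle\,\cdot\,\rangle$
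for the Gibbs state at inverse temperature $\beta$, and $m=\langle a_0\rangle$. At
$\mu=0$ the density is $1/2$. The pressure and the order parameter are
\[
 \psi(\beta,\mu,h)=\lim_{L\to\infty}\frac{\log\Tr\,e^{-\beta H}}{\beta L^d},\qquad
 m_*(\beta,\mu)=\lim_{h\downarrow0}\frac{\psi(\beta,\mu,h)-\psi(\beta,\mu,0)}{2h}.
\]
The case $\beta=\infty$ is realized by putting $\beta=L$ in the finite box, so that
$-\psi$ is the ground state energy per site. Fix any $\beta_0>0$. We call $\beta$
{\sl admissible} if $d\ge3$ and $\beta_0\le\beta\le\infty$, or if $d=2$ and
$\beta=\infty$.

\begin{thm}\label{main}
For every $\varepsilon>0$ there are positive constants $\mu_0,\delta_0,C$, depending only
on $d,\beta_0,\varepsilon$, such that the following hold for all admissible $\beta$.

{\rm (i)} $m_*(\beta,\mu)\ge m_*(\beta,0)-\varepsilon$ for $|\mu|\le\mu_0$.

{\rm (ii)} Suppose $m_*(\beta,0)\ge\varepsilon$ and $|\rho-1/2|\le\delta_0$. Then the
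system on $\Z^d$ with $h=0$ and a suitable $\mu$ has a translation invariant $\beta$-KMS
state $\omega$ (a ground state if $\beta=\infty$) such that
\[
 \omega(n_0)=\rho,\qquad \omega(a_0)\ge\varepsilon/2,\qquad
 0\le\omega(a_x^*a_0)-\omega(a_0)^2\le C|x|^{-1/5}\quad(x\ne0).
\]
The position point field of $\omega$ is mixing under translations.
\end{thm}

\noindent{\sl Remark:} The half-filled gas has long-range order, uniformly for all large
admissible $\beta$ \cite{DLS,KLS}, and long-range order bounds $m_*$ from below
\cite{KT}. So the hypothesis on $m_*(\beta,0)$ in (ii) holds for all large admissible
$\beta$, with $\varepsilon$ depending only on $d$. The gauge average of $\omega$ is a gauge
invariant equilibrium state with the same off-diagonal long-range order.

\medskip

The rest of the section is the proof. We work in the finite box with $|\mu|\le1$,
$0<h\le1$ and $\beta_0\le\beta\le L$, where $\beta=L$ if $d=2$. Constants $C,c$ never
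depend on $\beta,\mu,h,L$. ``For large $L$'' allows a threshold which depends on a lower
bound for $h$.

Points of space-time $\Lambda\times(\R/\beta\Z)$ are written $z=(x,t)$, and $|z|$ is the
distance to the origin. For operators placed at times $0\le t_1\le\dots\le t_k\le\beta$,
we put
\[
 \Big\langle\prod_jA_j(t_j)\Big\rangle=
 \frac{\Tr[e^{-(\beta-t_k)H}A_k\cdots e^{-(t_2-t_1)H}A_1e^{-t_1H}]}{\Tr\,e^{-\beta H}} .
\]
By H\"older's inequality its modulus is at most $\prod_j\|A_j\|$. Write $a_z$ for
$a_x(t)$, and so on, and define
\[
 \gamma(z)=\langle a_z^*a_0\rangle,\quad \alpha(z)=\langle a_za_0\rangle,\quad
 G(z)=\langle Y_zY_0\rangle,\quad
 g(z)=\tfrac12\big(G(z)+\langle X_zX_0\rangle-4m^2\big).
\]
Then $G(0)=1$, $g(0)=1-2m^2$, and for $z\ne0$
\[
 G(z)=\gamma(z)+\gamma(-z)-2\alpha(z),\qquad g(z)=\gamma(z)+\gamma(-z)-2m^2 .
\]
Let $\hat G(k,t)=\sum_xe^{ik\cdot x}G(x,t)$. We measure decay by the norm
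\[
 \|F\|^p=\sum_{x\in\Lambda}\ \sum_{t\in\tau_0\Z/\beta\Z}|F(x,t)|^p,\qquad
 p=6(d+1),\qquad \tau_0=\frac{\beta}{2\lceil\beta\rceil}.
\]

\begin{lem}\label{two}
{\rm (i)} $0\le\alpha(z)\le m^2\le\gamma(z)$ for $z\ne0$. Hence $0\le g\le G$.

{\rm (ii)} $\|G\|\le2\|g\|$, and $\sum_xG(x,t)^p$ is even in $t$ and non-increasing on
$[0,\beta/2]$.

{\rm (iii)} $\hat G(0,t)$ is non-increasing on $[0,\beta/2]$ and at most $C/h$, and
$\int_0^\beta\hat G(0,t)\,dt=2m/h$.

{\rm (iv)} If $\mu=0$, then $\|G\|\le K_0$ for large $L$, where $K_0=K_0(d,\beta_0)$.
\end{lem}
\pf All matrix elements of $e^{-tH}$ are non-negative, so $\alpha\ge0$. The rest of (i) is
Lemma \ref{LY} with two operators and $b=m$.

The spatial Fourier transforms of $G$ and of $\langle X_zX_0\rangle-4m^2$ have the form
$\langle A^*(t)A(0)\rangle$. They are therefore non-negative and convex in
$t\in[0,\beta]$, and they are symmetric about $\beta/2$ by spatial inversion. Thus
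$0\le\hat G\le2\hat g$, and $\hat G(k,\cdot)$ decreases on $[0,\beta/2]$. Since
$\sum_xG^p$ is a sum of products of Fourier coefficients, (ii) follows. The slope of
$\hat G(k,\cdot)$ at $0$ is given by a double commutator with $H$, and is bounded. So
\begin{equation}\label{FB}
 \hat G(k,t)\le\frac1t\int_0^\beta\hat G(k,s)\,ds,\qquad
 \hat G(k,0)\le\hat G(k,t)+Ct\qquad(0<t\le\beta/2).
\end{equation}
In the expansion of $\Tr[a_0e^{-\beta H}]$ in powers of $h$, the field supplies one more
creation than annihilation. Hence $h\sum_x\int(\gamma-\alpha)\,dt=m$, and (iii) follows.

At $\mu=0$ the Hamiltonian contains only $X$ and $Y$, which can be represented by real
matrices simultaneously. The infrared bound of \cite[\S4]{DLS}, which allows real
one-site terms, gives $\int_0^\beta\hat G(k,s)\,ds\le C|k|^{-2}$ for
$k\in(-\pi,\pi]^d\setminus\{0\}$. By (\ref{FB}),
\[
 \hat G(k,t)\le C\min\big\{t^{-1}|k|^{-2},\ |k|^{-1}+\beta^{-1}|k|^{-2}\big\}.
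\]
This is at most $C(1+t)^{-1/2}|k|^{-2}$ for $d\ge3$, and at most
$C(1+t)^{-1/2}|k|^{-3/2}$ for $d=2$, $\beta=L$. These powers of $|k|$ are locally in
$L^{p/(p-1)}$, so the Hausdorff--Young inequality bounds the contribution of $k\ne0$ to
$\|G\|$. By (iii), the contribution of $k=0$ vanishes as $L\to\infty$.\qed

Part (iv) and the Remark are our only uses of reflection positivity.

\medskip

The Dyson expansion of $\Tr\,e^{-\beta H}$ defines a probability law on periodic paths
$n:\R/\beta\Z\to\{0,1\}^\Lambda$. Each {\sl jump} of a path is either a {\sl hop} of a
particle along a bond, with weight $dt$, or a {\sl flip} at one site, with weight
$h\,dt$. There is a further factor $\exp(\mu\sum_x\int n_x\,dt)$. Take two independent
paths, a red one $n^\rr$ and a blue one $n^\bb$, and put $\sigma=n^\rr-n^\bb$.

The set $\{\sigma\ne0\}$ consists of vertical segments. At every jump, exactly one segment
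ends at each site involved. Join the two segments which end at the same hop. The resulting
curves are the {\sl strands}. A strand is either {\sl closed}, or {\sl open} with a flip
at each end. Orient the segments upwards where $\sigma=1$ and downwards where
$\sigma=-1$. This orients each strand consistently: it follows red hops and runs against
blue hops.

Exchanging the two colours on one strand reverses it and changes the colour of its jumps,
but preserves $n^\rr+n^\bb$ and the weight. Hence {\sl given $n^\rr+n^\bb$, the
orientations of the strands are independent and uniform}. We write $z\lr z'$ if $z$ and
$z'$ lie on the same strand. Put $s_z=0$ off the strands and $s_z=1$ on open strands, and
let $s_z$ be an independent uniform sign on each closed strand.

\begin{lem}\label{loops}
Let $S^+_z=a_z^*\otimes a_z$ and $S_z^-=a_z\otimes a_z^*$, acting on the two copies. For a
finite set $A$ of space-time points,
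\[
 \E\prod_{z\in A}s_z=\Big\langle\prod_{z\in A}(S_z^++S_z^-)\Big\rangle .
\]
Moreover, $m^2G(z)\le\P(0\lr z)\le2G(z)$.
\end{lem}
\pf Inserting $S_z^\pm$ in the expansion forces $z$ to lie on a strand and changes the
colour there, with no effect on $n^\rr+n^\bb$ or on the weight. So the orientation is
reversed at each insertion, and $S^+,S^-$ must alternate along a strand. When the signs
are summed, an open strand has two allowed orientations, as it has without insertions. A
closed strand has two if it carries an even number of insertions, and none otherwise. This
is the first identity.

Now insert $i(S^+-S^-)$ at $0$ and at $z\ne0$. Two insertions on one strand give the
factor $1$, and a single insertion on a strand gives $0$. Hence
$\P(0\lr z)=2\gamma(z)\gamma(-z)-2\alpha(z)^2$. The bounds follow from Lemma
\ref{two}(i) and $\gamma\le1$. For $z=0$ they follow from $\E s_0=2m^2$.\qed

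\noindent{\sl Remark:} In particular, the red particles on open strands form a point field
of intensity exactly $m^2$. It plays the role of the condensate component of \cite{TI},
although it is not independent of the other particles.

\medskip

Fix $m_0>0$ and $K<\infty$. Our bootstrap assumption is the following.

\medskip
\noindent{\bf Condition B.} {\sl $m\ge m_0$ and $\|g\|\le K$.}
\medskip

From now on constants may depend on $m_0$ and $K$. We call a finite set $A$ of space-time
points {\sl $\kappa$-sparse} if $\sum_{z'\in A\setminus\{z\}}G(z-z')\le\kappa$ for every
$z\in A$.

\begin{lem}\label{sparse}
There are $\kappa,c>0$ depending only on $m_0$ such that, if $m\ge m_0$ and $A$ is
$\kappa$-sparse, then
\[
 \P(\text{no open strand meets }A)\le e^{-c|A|},\qquad
 \P(\sigma\ne0\text{ on all of }A)\le e^{-c|A|}.
\]
\end{lem}
\pf Let $\kappa\le1$, $J\subset A$ and $\phi_z\in\{a_z,a_z^*\}$. By Lemma \ref{two}(i) the
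truncated correlations of the $\phi_z$ are bounded in modulus by $G$. So Lemma \ref{LY}
gives $|\langle\prod_{z\in J}(\phi_z-m)\rangle|\le\kappa^{|J|/2}$. Now
$S_z^++S_z^--2m^2$ is a sum of six terms, each with a centred factor in at least one
copy. Hence $|\E\prod_J(s_z-2m^2)|\le(6\sqrt\kappa)^{|J|}$, and
\[
 \E\prod_{z\in A}(1-s_z)\le(1-2m^2+6\sqrt\kappa)^{|A|}.
\]
The product is non-negative. If no open strand meets $A$, its mean over the signs is at
least $1$. This gives the first bound.

For the second it suffices to bound the probability that one copy takes prescribed values
on $A$. This is the expectation of a product of operators $a_z^*a_z$ or $a_za_z^*$, each of
which has mean at most $1-m^2$. Apply Lemma \ref{LY} to these $2|A|$ operators with $b=0$.
The linear term vanishes and $v\le|A|(1-m^2+\kappa/2)$. So the probability is at most
$(1-m^2+\kappa/2)^{|A|}$.\qed

The factorial moment densities of the jumps are at most $1$, by H\"older's inequality. So
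the number $N$ of jumps which touch a space-time region of volume $V$ satisfies
\begin{equation}\label{jumps}
 \P(N\ge j)\le(C_dV)^j/j! .
\end{equation}
The expected number of flips in the region is at most $2hV$.

\medskip

We now bring in \S2. Let $r$ be a large power of $2$ and $\tau=\tau_0r^{-d-1}$. The
{\sl grid points} are the points with time in $\tau\Z$. They are divided into the
{\sl faces} $(rv+[0,r)^d)\times\{j\tau\}$. These are indexed by the points $(v,j)$ of a
discrete torus $\T$ of dimension $D=d+1$, on which we use the maximum distance and its
balls $B(w,R)$. A {\sl cell} is the product of $[j\tau,(j+1)\tau]$ with the union of the
$2^d$ cubes indexed by
\[
 2v+(j,\dots,j)+\{0,1\}^d .
\]
The cells tile space-time like bricks. Each face belongs to two cells, and any two nearest
neighbour faces belong to a common cell. We call a cell {\sl mixing} if it contains no
flip, no hop crosses its lateral boundary, each copy has the same configuration on its top
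as on its bottom, and $\sigma=0$ at two or more sites of its bottom.

Condition on both copies at the grid points, on all flips, and on all hops between
different cells. The interiors of the cells are then independent. Take as wires all
passages of a strand from one cell to another, and all ends of open strands. An initial end
is incoming for its cell, and a final end is outgoing. The strands induce independent
bijections $\pi_c$.

\begin{lem}\label{mix}
In a mixing cell every bijection has conditional probability at least $\epsilon_*>0$, where
$\epsilon_*$ depends only on $d,\beta_0,r$.
\end{lem}
\pf The conditional law does not depend on $\mu$ or $h$. There are finitely many boundary
data, and $\tau$ ranges in a compact subset of $(0,\infty)$. So it is enough to realize
each bijection by a finite sequence of hops.

Call a site {\sl free} if $\sigma=0$ there. The contents of a free site and of any
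neighbour can be exchanged by at most two hops, and a strand at the neighbour moves with
its content. Two adjacent non-free sites can also be exchanged. Indeed, the cube without
these two sites is connected, so we can bring two free sites to the other corners of a unit
square containing them. We move the two strands half way round this square, restore the two
free contents, and undo the transport. Thus every permutation of the contents is possible.

For adjacent sites with $\sigma=1$ and $\sigma=-1$, a red hop followed by its inverse joins
the two lower segments to each other, and likewise the two upper ones. Any bijection has as
many pairs within the bottom of the cell as within the top. We create these pairs by the
last move, and finish with a permutation.\qed

Condition in addition on the cycles of $\pi$, and discard their wires. What remains is a
random wiring as in \S2, and it satisfies Condition M. Its wires lie on the open strands,
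and its sinks are their final ends. We may also first {\sl cut} the wire at one given grid
point into a sink and a new initial end. In that case the strand through this point is
retained even if it is closed.

Call a face {\sl good} if it meets an open strand and both of its cells are mixing, and
{\sl bad} otherwise. A {\sl bad cluster} is a component of the set of bad faces, where
faces at maximum distance one count as adjacent.

\begin{lem}\label{peierls}
Assume Condition B, and let $r\ge r_0(d,\beta_0,m_0,K)$. For every $q$, the probability
that a given face lies in a bad cluster of diameter at least $R$ is at most
$C_{q,r}R^{-q}$.
\end{lem}
\pf Here $C,c$ do not depend on $r$. By Lemma \ref{two}(ii), $G$ exceeds $\theta$ at no
more than $C\theta^{-p}$ points of time zero, and at no more than $Cr^{D}\theta^{-p}$ grid
points. Let $n_0=\lceil(\log r)^2\rceil$. For large $r$ we can therefore choose greedily,
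in each face, a $\kappa/2$-sparse set of $n_0$ points. Put
\[
 \theta_j=\kappa4^{-j-1}/n_0,\qquad b_j=\lceil C_0r^D\theta_j^{-p}\rceil,\qquad
 \ell_0=100n_0,\qquad \ell_{j+1}=b_j\ell_j,
\]
with a large constant $C_0$. Let $\T_j$ be a maximal $\ell_j$-separated subset of $\T$. For
$v\in\T_j$, let $E_j(v)$ be the event that a path of bad faces leads from $B(v,\ell_j)$ out
of $B(v,2\ell_j)$.

Suppose $E_{j+1}(v)$ occurs. Along the path we find at least $b_j/20$ points $w\in\T_j$ at
mutual distances at least $18\ell_j$, such that $E_j(w)$ occurs and
$B(w,3\ell_j)\subset B(v,3\ell_{j+1})$. Fix one of them, $w$. A given displacement can lead
from $B(w,3\ell_j)$ to $B(w',3\ell_j)$ for at most one of the others. By the choice of
$b_j$, there is a $w'$ such that $G\le\theta_j$ between all grid points of these two balls.

Iterating, we see that $E_n(v)$ produces a binary tree with $k=2^n$ leaves, at each of
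which $E_0$ occurs. The number of possible trees is at most
\[
 \prod_{j<n}(Cb_j)^{D2^{n-j}}\le r^{Ck}.
\]
Select one face in $B(w,3\ell_0)$ for each leaf $w$. The points chosen in these faces form
a $\kappa$-sparse set, because $n_0\sum_j2^j\theta_j\le\kappa/2$.

If $E_0(w)$ occurs, then $B(w,3\ell_0)$ contains a face which meets no open strand, or a
face on which $\sigma$ never vanishes, or at least $n_0$ jumps. Indeed, if the first two
alternatives fail, each face of the bad path has a cell touched by a jump. One of the three
alternatives holds for at least $k/3$ leaves. For the first two we sum over the selected
faces and use Lemma \ref{sparse}. For the third we use (\ref{jumps}), noting that each ball
has space-time volume at most $C\ell_0^D/r$. For large $r$ we obtain
\[
 \P(E_n(v))\le(r^Ce^{-cn_0})^k\le2^{-2^n}.
\]
Since $\log\ell_n\le C_r(1+n^2)$, the lemma follows.\qed

In the next three lemmas we assume Condition B and fix $r\ge r_0$, and constants may depend
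on $r$. For a face $o$ and a large $R\le CL$, put
\[
 \lambda(w)=(R+|w-o|)^{1/(100D)} .
\]
Declare $o$ itself to be bad, so that a cut made in $o$ does no harm. Let ${\cal A}(o,R)$ be
the event that the cluster of every bad face $w$ has diameter at most $\lambda(w)$. By
Lemma \ref{peierls},
\begin{equation}\label{A}
 \P({\cal A}(o,R))\ge1-C/R .
\end{equation}
A wire is {\sl near} $w$ if it belongs to a cell of which $w$ is a face. Two wires are
{\sl joined inside} a ball if they are joined in $\Gamma$ by edges of cells which have a face
in that ball. We write ${\cal E}(B)$ for the sum of ${\cal E}_c$ over the cells with a face
in $B$.

\begin{lem}\label{giant}
On ${\cal A}(o,R)$, for large $L$, we can assign to each face $w$ a wire $e_w$ of an open
strand, lying on a face of $B_w=B(w,C\lambda(w))$, with the following properties.

{\rm (i)} For nearest neighbours $w,w'$, the wires $e_w,e_{w'}$ are joined inside $B_w$. In
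particular all $e_w$ lie in one component $\cal K$ of $\Gamma$.

{\rm (ii)} A path of $\Gamma$ which starts near $w$ and leaves $B_w$ passes through a mixing
cell in $B_w$, and its first wire is joined to $e_w$ inside $B_w$.
\end{lem}
\pf Let $S$ be a bad cluster. Its {\sl exterior} is the nearest neighbour component of
$\T\setminus S$ which contains the distant faces, and its {\sl hull} is the complement of
the exterior. The hull lies within distance ${\rm diam}\,S$ of any point of $S$. The faces
of the exterior at distance one from $S$ form a set $\partial S$ of good faces.

This set is connected by nearest neighbour steps. That is the boundary connectivity theorem
of \cite{T}, which applies when the cycle space of the nearest neighbour graph is generated
by cycles whose vertices are pairwise adjacent in the larger graph. Here it is generated by
the unit squares and one winding cycle in each direction. Since $d\ge2$, the winding cycles
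can be taken far from $S$, where adding their chords has no effect.

Call a face {\sl exposed} if it lies in no hull. Exposed faces are good. If the hull of $S$
is maximal, all faces of $\partial S$ are exposed, since a hull containing one of them would
contain $S$. Hence every nearest neighbour path from $w$ of diameter $10\lambda(w)$ contains
an exposed face. Also, a shortest path between two exposed faces within $C\lambda(w)$ of $w$
can be diverted along the sets $\partial S$, to give a path of good faces within
$C'\lambda(w)$ of $w$. Wires on consecutive faces of such a path belong to a common mixing
cell, and so are adjacent in $\Gamma$.

Choose $e_w$ on an exposed face closest to $w$. Then (i) is clear. The faces of the cells
along a path of $\Gamma$ form a nearest neighbour connected set. So the path in (ii) passes
through a cell with an exposed face close to $w$. That cell is mixing, and (ii) follows.\qed

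We can now improve the decay assumed in Condition B.

\begin{lem}\label{decay}
For large $L$, $G(z)\le C|z|^{-1/5}$ at all grid points $z\ne0$.
\end{lem}
\pf Let $o$ be the face of the origin and $R$ its distance from the face of $z$. We may
assume that $R$ is large. Cut the wire at the origin, if there is one, and apply Theorem
\ref{wiring} to the indicator $f$ of the new sink. Then $0\le u\le1$ and
$\sum{\cal E}_c\le1$. By symmetry under the exchange of colours,
\[
 \P(0\lr z)\le2\,\E\,u(z),
\]
where $u(z)=0$ unless both $0$ and $z$ carry wires. By Lemma \ref{loops} it suffices to show
$\E\,u(z)\le CR^{-1/5}$.

We work on ${\cal A}(o,R)$. Put $U(w)=u(e_w)$. Let $U_B$ be the average of $U$ over a ball
$B$, and $\bar U$ its average over $\T$. Our assumptions on $d$ and $\beta$ give
$|B(w,s)|\ge cs^3$ for $s\le{\rm diam}\,\T$. So the Poincar\'e inequality on boxes yields
\[
 |U_{B(w,s)}-U_{B(w,2s)}|^2\le\frac Cs\sum_{B(w,2s)}|\nabla U|^2 .
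\]
By Theorem \ref{wiring}(i) and Lemma \ref{giant}(i), the last sum is at most
$C\lambda^{2D}{\cal E}(B(w,2s+C\lambda))$, where $\lambda$ is the maximum of
$\lambda(\cdot)$ on $B(w,2s)$.

Let $R\le\Delta\le{\rm diam}\,\T$, and let $e\in\cal K$ be near a face $w\in B(o,\Delta)$.
Sum over dyadic $s$, separately below and above $\sqrt\Delta$, and compare $u(e)$ with
$U(w)$ by Lemma \ref{giant}(ii). This gives
\[
 |u(e)-\bar U|\le C\Delta^{1/100}
 \Big({\cal E}\big(B(w,3\sqrt\Delta)\big)^{1/2}+\Delta^{-1/4}\Big).
\]
Consequently, among any $c\sqrt\Delta$ such wires at mutual distances at least
$7\sqrt\Delta$, there is one for which
\begin{equation}\label{one}
 |u(e)-\bar U|\le C\Delta^{-1/5}.
\end{equation}

If $u(z)>0$, Theorem \ref{wiring}(ii) gives a path from $z$ to the origin on which
$u\ge u(z)$. This path lies in $\cal K$. So (\ref{one}) with $\Delta=R$ shows that
$u(z)\le\bar U+CR^{-1/5}$.

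It remains to bound $\bar U$. Take $\Delta={\rm diam}\,\T$, which is of order $L$. Fix
$c\sqrt\Delta$ faces $w_i$ at distances at least $10\sqrt\Delta$ from each other and from
$o$. If the strand through $e_{w_i}$ leaves $B(w_i,\sqrt\Delta)$, then by Lemma
\ref{giant}(ii) it passes through so many mixing cells that it contains at least $L^{2/5}$
grid points. By Lemmas \ref{two}(iii) and \ref{loops}, the expected number of pairs of grid
points $z'\lr z''$ with $z'$ in a face of $B_{w_i}$ is at most $CL^{1/100}/h$.

Thus for large $L$, outside an event of probability $L^{-1/3}$, at least half of these
strands end in their balls. Their sinks lie in $\cal K$, and $u=0$ there. Now (\ref{one})
gives $\bar U\le CL^{-1/5}$. Together with (\ref{A}), this completes the proof.\qed

The constant in Lemma \ref{decay} may be much larger than $K$. To recover Condition B we
must therefore control short distances in another way. Fix a cell. For one copy, let $\xi$
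be the configuration on its faces. Let $\cal Q$ be the event that the cell contains no flip
and that no hop crosses its lateral boundary. By (\ref{jumps}),
$\P({\cal Q})\ge1-C_d/r\ge1/2$. Put $q(\xi)=\P(\xi\,|\,{\cal Q})$.

\begin{lem}\label{freeze}
For large $L$, \ $|h\,\partial_hq(\xi)|\le Ch^c$ \ and \ $|\partial_\mu q(\xi)|\le C/h$.
\end{lem}
\pf For a vector $\zeta$ with entries in $[0,1]$, let $W=1_{\cal Q}e^{\zeta\cdot\xi}$. It is
enough to prove the same bounds for $M=\E[W\xi_z]/\E W$, for every point $z$ of the faces.
Indeed, these are the derivatives in $\zeta$ of $\log\sum_\xi q(\xi)e^{\zeta\cdot\xi}$, which
vanishes at $\zeta=0$, and the exponentials with entries of $\zeta$ in $\{0,1\}$ span all
functions of $\xi$.

Let $N^\rr,N^\bb$ be the total numbers of flips. Writing covariances with two copies, we get
\[
 h\,\partial_hM=\frac{\E[W^\rr W^\bb\sigma_z(N^\rr-N^\bb)]}{2(\E W)^2},\qquad
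 \partial_\mu M=\frac{\E[W^\rr W^\bb\sigma_z\sum_x\int\sigma_{(x,t)}dt]}{2(\E W)^2}.
\]
The factor $W^\rr W^\bb$ depends only on $n^\rr+n^\bb$. Averaging over orientations
therefore leaves only the contribution of the strand through $z$. The bound on
$\partial_\mu M$ follows from Lemmas \ref{two}(iii) and \ref{loops}.

Now use the wiring without a cut, and let $f=1$ on red sinks and $f=-1$ on blue sinks. By
reversal, the two ends of the strand contribute equally to the first numerator. So that
numerator equals
\[
 2\,\E[\Phi_zf({\rm end}(z))]=2\,\E[\Phi_zu(z)],\qquad
 \Phi_z=W^\rr W^\bb\sigma_z1_{\{z\text{ is on an open strand}\}} .
\]
Here we have used that $\Phi_z$ is determined by the data on which we conditioned.

We have $|u|\le1$, and $\sum{\cal E}_c$ is at most the number of flips. Hence there is a face
$o$ with $\E\,{\cal E}(B(o,2R))\le CR^Dh$. Outside an event of probability $C/R+CR^Dh$, the
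event ${\cal A}(o,R)$ occurs and the cells of $B(o,2R)$ contain no flip. By Lemma
\ref{giant}, all wires near $B(o,R)$ are then joined inside $B(o,2R)$. By Theorem
\ref{wiring}(i), the oscillation of $u$ on them is at most $C(R^D{\cal E}(B(o,2R)))^{1/2}$.

The quantity $\E[\Phi_zf({\rm end}(z))]$ is unchanged when the cell and $z$ are translated by
a period of the tiling. Let $\bar\Phi$ be the average of $\Phi_z$ over the translates in
$B(o,R)$, of which there are at least $cR^3$. We obtain
\[
 |\E[\Phi_zu(z)]|\le C/R+CR^D\sqrt h+\E|\bar\Phi| .
\]
Independence of the orientations gives
$|\E\Phi_z\Phi_{z'}|\le C\P(z\lr z')\le CG(z-z')$. So $\E\bar\Phi^2\le CR^{-3/p}$ by
H\"older's inequality and Condition B. Now take $R=h^{-1/(4D)}$. If this $R$ is not large,
the claimed bound is trivial.\qed

\begin{lem}\label{approx}
Given $R_1$ and $\delta>0$, there are $r\ge r_0$, $h_1>0$ and $C$ with the following property. For
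$0<|z|\le R_1$ there is a function $F_z$, independent of $\mu,h$ and bounded by $C$, such
that
\[
 \Big|\gamma(z)-\sum_\xi q(\xi)F_z(\xi)\Big|\le\delta\qquad\text{for }|\mu|,h\le h_1
 \text{ and large }L .
\]
\end{lem}
\pf Let $z=(x,t)$ with $0\le t\le\beta/2$. Negative times are treated by exchanging $a$ and
$a^*$. The map ${\cal L}=[H,\cdot\,]$ is self-adjoint for the inner product
$\langle A^*B\rangle$, and $\gamma(z)=\langle a_x^*e^{-t\cal L}a_0\rangle$. The spectral
measure in this formula is dominated in modulus by the spectral measure $\nu$ of $a_0$. We
have $\int e^{-2tE}d\nu\le1$. The usual bound $\|{\cal L}^ka_0\|\le C^kk!$ gives
$\int e^{c|E|}d\nu\le C$.

By the first inequality, truncating $e^{-tE}$ at a large height causes a uniformly small
error. The truncated function can be approximated by polynomials in the supremum norm with
weight $e^{-c|E|}$ (Bernstein's theorem), and finitely many polynomials serve for all
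$t\le R_1$. For small $\mu,h$ we may put $\mu=h=0$ in these polynomials of $\cal L$. Hence
$|\gamma(z)-\langle A\rangle|\le\delta/2$, where $A$ is taken from a finite list of local
operators which conserve the particle number.

Take $r$ so large that a translate of $A$ fits into the cell. Let $H'$ be $H$ without the
field inside the cell and without the bonds across its boundary. Since
$\tau\|H-H'\|\le C_d/r$, the Dyson expansion and H\"older's inequality give
\[
 \Big|\langle A\rangle-\frac{\Tr[e^{-(\beta-\tau)H}Ae^{-\tau H'}]}{\Tr\,e^{-\beta H}}\Big|
 \le C_d\|A\|/r .
\]
The fraction equals $\P({\cal Q})\sum_\xi q(\xi)F_z(\xi)$, with
\[
 F_z(\xi)=\frac{\langle\xi^{\rm top}|Ae^{-\tau H_0}|\xi^{\rm bottom}\rangle}
 {\langle\xi^{\rm top}|e^{-\tau H_0}|\xi^{\rm bottom}\rangle},
\]
where $H_0$ is the hopping term inside the cell. The denominator is positive when top and
bottom have equal particle numbers. Otherwise the numerator vanishes too, and we put
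$F_z=0$. Since $\P({\cal Q})\ge1-C_d/r$, it remains to take $r$ large.\qed

\noindent({\sl Proof of Theorem \ref{main}})

\noindent We may assume $m_*(\beta,0)\ge\varepsilon$. Take $m_0=\varepsilon/2$ and
$K=K_0+1$ in Condition B. Let $h_0$ be small, $\mu_0=h_0^2$, $|\mu|\le\mu_0$ and
$0<h\le h_0$. In the parameter plane, consider the path made of the two segments
\[
 (0,h_0)\longrightarrow(\mu,h_0)\longrightarrow(\mu,h).
\]
Mark the quantities at its starting point by ${}^\circ$. By convexity of the pressure and
Lemma \ref{two}, for large $L$ we have $m^\circ\ge m_*(\beta,0)-\varepsilon/8$ and
$\|g^\circ\|\le K_0$.

We claim that $h_0=h_0(d,\beta_0,\varepsilon)$ can be chosen so that the following holds for
large $L$. If Condition B holds on an initial part of the path, then at the end of that part
\begin{equation}\label{better}
 |m-m^\circ|\le\varepsilon/4,\qquad \|g\|\le K_0+1/2 .
\end{equation}

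Lemma \ref{decay}, used with $r=r_0$, gives $0\le g,g^\circ\le C_1|z|^{-1/5}$. As $p/5>D$,
there is $R_2$ such that the part of $g$ outside radius $R_2$ has norm at most $1/4$. Let
$\delta>0$, and choose a site $x_*$ with $|x_*|\ge R_2$ and $C_1|x_*|^{-1/5}\le\delta$. Apply
Lemma \ref{approx} with $R_1=|x_*|$, and integrate Lemma \ref{freeze}, for the value of $r$ so
obtained, along the path. For $0<|z|\le R_1$ this gives
\[
 |\gamma(z)-\gamma^\circ(z)|\le2\delta+C(\mu_0/h_0+h_0^c)\le3\delta ,
\]
if $h_0$ is small enough. At both ends, $m^2$ is within $\delta$ of $\gamma(x_*,0)$. Hence
$|m^2-(m^\circ)^2|\le5\delta$, and $|g-g^\circ|\le16\delta$ within radius $R_2$. If $\delta$
was chosen small in terms of $R_2$ and $\varepsilon$, (\ref{better}) follows.

The bounds (\ref{better}) are strictly better than Condition B, and $m$ and $g$ are continuous
in the parameters in a finite box. So Condition B and (\ref{better}) hold on the whole path.
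Thus for $|\mu|\le\mu_0$, $0<h\le h_0$ and large $L$,
\begin{equation}\label{final}
 m\ge m_*(\beta,0)-\varepsilon/2,\qquad 0\le g(x,0)\le G(x,0)\le C_1|x|^{-1/5}.
\end{equation}
Integrating the first inequality in $h$ and letting $L\to\infty$ proves (i).

For (ii) we must show that the density moves with $\mu$. Conjugate the Gibbs state at $(0,h)$
by $\exp(i\vartheta\sum_xY_x/2)$. Its entropy is unchanged. Its energy per site grows by at
most $C\vartheta^2$, since the first order term vanishes by stationarity. Its density becomes
$1/2\pm m\sin\vartheta$. By the variational principle, the finite volume pressure at
$(\pm\mu_0,h)$ therefore exceeds that at $(0,h)$ by at least $c\varepsilon^2\mu_0^2$. By
convexity, the density covers $[1/2-\delta_0,1/2+\delta_0]$ as $\mu$ runs through
$[-\mu_0,\mu_0]$, where $\delta_0=c\varepsilon^2\mu_0$.

Choose $\mu=\mu(L,h)$ so that the density is $\rho$. Let $L\to\infty$ and then $h\to0$ along
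subsequences. The limit $\omega$ is a translation invariant KMS state, or ground state, for
the limiting $\mu$ and $h=0$ \cite[Proposition 5.3.25]{BR}. The stated bounds follow from
(\ref{final}).

Finally, let $F,F'$ be bounded functions of the configuration in finite sets $A,A'$ at time
zero. Twice their covariance is $\E[(F(n^\rr)-F(n^\bb))(F'(n^\rr)-F'(n^\bb))]$. If no strand
joins $A$ to $A'$, reversing all strands which meet $A$ changes the sign of the integrand. So
the covariance is at most $C_{F,F'}\,{\rm dist}(A,A')^{-1/5}$ in modulus, by Lemma
\ref{loops} and (\ref{final}). This bound passes to the limit, and the point field of
$\omega$ is mixing.\qed

\appendix

\section{Zeros of generating polynomials}

Let $\cal P$ be the class of polynomials which either vanish identically, or have no zero
when all variables have positive real part. The first lemma is a form of Asano's
contraction \cite{A}.

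\begin{lem}\label{asano}
If $A+Bu+Cv+Duv\in\cal P$, where $A,B,C,D$ are polynomials in other variables, then
$A+D\in\cal P$.
\end{lem}
\pf We may assume that the polynomial is not zero. For small $\delta>0$, substitute
$u=v=(w+\delta)/(1+\delta w)$ and multiply by $(1+\delta w)^2$. For fixed values of the other
variables in the right half plane, we get a quadratic $A_\delta+B_\delta w+D_\delta w^2$ with
$D_\delta\ne0$, whose roots $w_1,w_2$ have negative real parts. Hence
$A_\delta+D_\delta=D_\delta(1+w_1w_2)\ne0$. Let $\delta\to0$ and use Hurwitz's theorem.\qed

\begin{lem}\label{LY}
Let each of $\phi_1,\dots,\phi_k$ be an operator $a^*$ or $a$ at a space-time point, with a
prescribed order at coinciding points. Put $\epsilon_j=1$ for $a^*$ and $\epsilon_j=-1$ for
$a$, and let $b\in\R$. Then
\[
 Q(w)=\Big\langle\prod_{j=1}^k\big(1+\epsilon_jw(\phi_j-b)\big)\Big\rangle
\]
has only real zeros. If $Q(w)=1-vw^2+O(w^3)$, then $v\ge0$ and
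\[
 \Big|\Big\langle\prod_{j=1}^k(\phi_j-b)\Big\rangle\Big|\le(2v/k)^{k/2}.
\]
\end{lem}
\pf Associate with an operator $A$ the symbol $\sum_{n,n'}\langle n|A|n'\rangle u^nv^{n'}$.
For $\delta>0$, the operators $e^{\delta\mu n_x}$, $1+\lambda a_x^*$, $1+\lambda a_x$ and
$1+\delta a_x^*a_y$ have the symbols
\begin{gather*}
 1+e^{\delta\mu}u_xv_x,\qquad 1+u_x(v_x+\lambda),\qquad 1+(u_x+\lambda)v_x,\\
 u_xv_y\big[(v_x+u_x^{-1})(u_y+v_y^{-1})+\delta\big],
\end{gather*}
times a factor $1+uv$ for each other site. All these are in $\cal P$, with $\lambda$ counted
as a variable, since a product of two numbers in the right half plane is never a negative
real number.

The trace of a product of such operators is obtained from the product of their symbols by the
contractions of Lemma \ref{asano}. It is positive for positive $\lambda$'s, so it does not
vanish when all $\lambda$'s have positive real part. By gauge invariance, it is unchanged when
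the $\lambda$'s of the $a^*$ are multiplied by $e^{-i\vartheta}$ and those of the $a$ by
$e^{i\vartheta}$.

Approximate each $e^{-tH}$ in $Q$ by a Trotter product of the above operators, in which the
$\lambda$'s are positive. For ${\rm Im}\,w>0$ we have
\[
 1+\epsilon_jw(\phi_j-b)=(1-\epsilon_jbw)(1+\epsilon_jw_j\phi_j),\qquad
 w_j=\frac{w}{1-\epsilon_jbw},\qquad {\rm Im}\,w_j>0 .
\]
A gauge rotation with $\vartheta$ slightly less than $\pi/2$ puts all coefficients in the right
half plane. So the approximations of $Q$ have no zero in the upper half plane. By Hurwitz's
theorem and $Q(0)=1$, the same is true of $Q$.

Since $Q$ is real, $Q(w)=\prod_{j=1}^k(1+r_jw)$ with real $r_j$. If the linear term vanishes,
then $\sum r_j^2=2v$. The bound on the top coefficient $\prod r_j$ is now the inequality
between the arithmetic and geometric means.\qed

\end{document}
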